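# The compressible Euler limit of the one-dimensional hard-sphere Boltzmann equation for general data, including expansion into vacuum

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the hard-sphere Boltzmann equation in one space dimension we prove that the relative entropy with respect to any Lipschitz Euler flow stays below a constant times its initial value plus the Knudsen number. No control of large velocities uniform in the Knudsen number is assumed. We also obtain the Euler limit for rarefaction waves and contact discontinuities of any strength, and for a gas expanding into a true vacuum. The main new estimate bounds the entropy flux across particle paths by a small multiple of the entropy dissipation.

## 1. Introduction

Let $\Omega=\mathbb R/\ell\mathbb Z$ with $\ell\ge1$, and let $v\in\mathbb R^3$. We study
$$\partial_tF+v_1\partial_xF=\frac1\varepsilon Q(F,F),\qquad Q(F,F)=\iint|v-w|\,(F'F'_*-FF_*)\,d\sigma\,dw. \tag{1}$$
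Here $d\sigma$ is the uniform probability on $S^2$, and $F_*,F',F'_*$ are the values of $F$ at $w,v',w'$, where $v',w'=\frac12(v+w\pm|v-w|\sigma)$.

A *solution* is a nonnegative distributional solution $F\in C([0,T];L^1)$ such that $\langle v\rangle^qF$ is bounded for some $q>6$. By Zhu [Z, Corollary 1.2], every datum $F_0\geq0$ with $\langle v\rangle^qF_0\in L^\infty$ has a unique global solution. None of our constants depends on this weighted bound.

For $U=(\rho,u,\theta)$ put $M_U=\rho(2\pi\theta)^{-3/2}e^{-|v-ue_1|^2/2\theta}$. The formal limit of (1) is $M_U$, where $U$ solves the Euler system
$$\rho_t+(\rho u)_x=0,\quad(\rho u)_t+(\rho u^2+\rho\theta)_x=0,\quad(\rho u^2+3\rho\theta)_t+(\rho u^3+5\rho u\theta)_x=0. \tag{2}$$
Write
$$H(F|M)=\int\Big(F\log\frac FM-F+M\Big)dv,\qquad\mathcal H=\int_\Omega H\,dx,$$
$$D=\frac14\iiint|v-w|(F'F_*'-FF_*)\log\frac{F'F'_*}{FF_*}\,d\sigma\,dv\,dw,\qquad\Sigma(t)=\frac1\varepsilon\int_0^t\!\!\int_\Omega D\,dx\,ds .$$

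### Previous results

The known derivations of (2) from (1) are perturbative.

- **Smooth flows.** Nishida [N] and Ukai–Asano [UA] treat analytic data. Caflisch [Ca] and Guo–Jang–Jiang [GJJ] treat data prepared by a Hilbert expansion.
- **Discontinuous flows.** Yu [Y], Xin–Zeng [XZ], Huang–Wang–Yang [HWY] and Huang–Wang–Wang–Yang [HWWY] construct solutions near approximate wave profiles, with restrictions on the wave strength. Choe–Kang–Kim [CKK] treat weak Riemann solutions with shocks. They require the squared initial error, including two scaled derivatives, to be a small multiple of $\varepsilon$.
- **Vacuum.** Huang–Li–Wang [HLW] and Li–Wang–Wang [LWW] obtain rarefaction waves with vacuum as limits of Navier–Stokes solutions of positive density. I know of no such result for (1).

It is a long-standing problem to derive (2) assuming only that the initial relative entropy tends to zero; see [SR, Chapter 6]. The obstacle is the energy flux, which is cubic in $v$ and is not controlled by the entropy. Berthelin–Vasseur [BV] treated isentropic kinetic models. Even for the BGK model with temperature, the recent result of Alves [A] assumes uniform bounds on the sixth moment, the bulk velocity, the temperature and its inverse.

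### New results

We solve this problem for hard spheres in one space dimension.

**Theorem 1.** Let $U$ be a Lipschitz solution of (2) on $[0,T]\times\Omega$ with $\rho,\theta>0$. There is $C=C(U,T,\ell)$ such that, for every $\varepsilon\in(0,1]$ and every solution of (1),
$$\sup_{t\le T}\mathcal H(F(t)|M_{U(t)})+\Sigma(T)\le C\big(\mathcal H(F_0|M_{U(0)})+\varepsilon\big).$$

Call $U$ *shock-free* if it is the limit in $C([0,T];L^1(\Omega))$ of Lipschitz solutions $U^k$ of (2) that take values in one compact subset of $\{\rho,\theta>0\}$ and satisfy $\partial_xu^k\ge-\Lambda$ for one constant $\Lambda$.

**Theorem 2.** If $U$ is shock-free and $\mathcal H(F_0^\varepsilon|M_{U(0)})\to0$ as $\varepsilon\to0$, then $\sup_{t\le T}\mathcal H(F^\varepsilon(t)|M_{U(t)})\to0$.

For example, take piecewise $C^1$ data that are constant on each side near each jump. Suppose each jump resolves, without vacuum, into rarefactions and a contact discontinuity of *arbitrary strength*. Then the local-in-time solution is shock-free. To obtain $U^k$ near a jump, take the Riemann solution at time $t+1/k$ and smooth the contact at constant velocity and pressure.

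Next let $U^{\rm vac}$ be the Euler flow on $\mathbb R$ that starts from the state $(1,0,\frac35)$ on $[0,1]$ and vacuum elsewhere. It is written out in Section 7 and occupies $[-3t,1+3t]$. We set $M_U=0$ in the vacuum.

**Theorem 3.** Let $T>0$, $\ell>1+6T$ and $M_0=M_{U^{\rm vac}(0)}$. Suppose that
$$\iint\Big(\langle v\rangle^2|F_0^\varepsilon-M_0|+|F_0^\varepsilon\log F_0^\varepsilon-M_0\log M_0|\Big)dx\,dv\to0,$$
for instance $F_0^\varepsilon=M_0$. Then $\sup_{t\le T}\|F^\varepsilon(t)-M_{U^{\rm vac}(t)}\|_{L^1(\Omega\times\mathbb R^3)}\to0$.

From now on, unbarred quantities are moments of $F$:
$$(\rho,\ \rho u,\ \rho u^2+P)=\int(1,v_1,v_1^2)F\,dv,\qquad(h,\Phi)=\int(1,v_1)F\log F\,dv,$$
$$J=\rho\Phi-\rho uh=\frac12\iint(v_1-w_1)FF_*\log\frac F{F_*}\,dv\,dw .$$
Thus $J/\rho$ is the flux of $h$ across particle paths. Let $M_\circ=M_{(1,0,1)}$. All three theorems rest on the following estimate, which holds whether or not shocks form.

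**Theorem 4.** If $\mathcal H(F_0|M_\circ)\le K$, then for $t\le T$ and $0<r\le\frac12$,
$$\int_0^t\!\!\int_\Omega|J|\le C\Big(\varepsilon+\frac1{|\log r|}\Big)\Sigma(t)+\frac{C\varepsilon|\log r|}{r},\qquad C=C(K,T,\ell).$$
In particular $\|J\|_{L^1}\le C/|\log\varepsilon|$ for $\varepsilon\le\frac14$.

We do not prove convergence to flows with shocks, and the method is specific to one space dimension.

### Method

We follow the scheme of [LWW]: weight the relative entropy by the reference temperature, use its good sign in expanding flow, and cut off the vacuum along the rarefaction curve. For the weight see also [D, LYYZ, BF], and for the sign see [NYZ].

At the kinetic level this weight cancels the cubic energy flux exactly and leaves the entropy flux instead. We evaluate the reference flow at the mass coordinate *of the Boltzmann solution*. The remaining flux is then $J$, which scales like $D$. Section 3 bounds $J$ by $D$ and the collision rate, and Section 4 bounds the collision rate.

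## 2. Preliminaries

Solutions conserve mass and momentum locally and energy globally. They also satisfy
$$\partial_th+\partial_x\Phi\le-D/\varepsilon,\qquad\mathcal H(F(t)|M_\circ)+\Sigma(t)\le\mathcal H(F_0|M_\circ). \tag{3}$$
To see this, multiply (1) by $1+\log(F+\lambda)$, symmetrize and let $\lambda\downarrow0$. Fatou's lemma applies because the symmetrized integrand is at least $-|v-w|G\log(C/G)$, where $G=\max(FF_*,F'F'_*)$, and this is integrable.

We use Young's inequality
$$\varphi F\le\big(F\log(F/M)-F+M\big)+M(e^\varphi-1). \tag{4}$$
For Maxwellians with parameters in a compact set, and $H=H(F|M)$, we have
$$\|\sqrt F-\sqrt M\|_2^2\le H,\qquad\int\langle v\rangle^2|F-M|\,dv\le C(\sqrt H+H), \tag{5}$$
$$H(F|M_{U_1})\le C\big(H(F|M_{U_2})+|U_1-U_2|^2\big). \tag{6}$$
The first bound is elementary and holds for every $M$. The second follows from (4) with $\varphi=\lambda\langle v\rangle^2\operatorname{sgn}(F-M)$, optimized over small $\lambda$. For (6), apply (5) to the last term of
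$$H(F|M_1)=H(F|M_2)+H(M_2|M_1)+\int(F-M_2)\log(M_2/M_1)\,dv.$$

Put $f=\sqrt F$, $z=v-w$, $d\mu=|z|\,d\sigma\,dv\,dw$ and
$$N=\iint|z|FF_*\,dv\,dw .$$
Let $V=L^2(\langle v\rangle dv)$ and $W=L^2(|z|\,dv\,dw)$. The average $\mathcal PG=\int G(v',w')\,d\sigma$ is an orthogonal projection on $W$. From $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$ and Cauchy–Schwarz,
$$2\|(I-\mathcal P)(f\otimes f)\|_W^2=\int(ff_*-f'f'_*)^2d\mu\le D,\qquad\int|Q(F,F)|\,dv\le2\sqrt{ND}. \tag{7}$$

We need three classical facts [CIP, Chapters 3 and 7]. In them $\gamma$ is the square root of a Maxwellian, with any bulk velocity in $\mathbb R^3$, and $\mathcal N_\gamma=\gamma\operatorname{span}\{1,v,|v|^2\}$.

**(F1)** A nonzero integrable $F\ge0$ with $FF_*=F'F'_*$ a.e. is a Maxwellian.

**(F2)** The map $g\mapsto\mathcal P(g\otimes\gamma)$ is compact from $L^2$ to $W$. Indeed, its composition with its adjoint is half the gain part of the linearized collision operator, which is compact.

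**(F3)** $\operatorname{dist}_V(g,\mathcal N_\gamma)\le C\|(I-\mathcal P)(\gamma\otimes g+g\otimes\gamma)\|_W$. This is the spectral gap. By scaling, $C$ is locally uniform in the parameters of $\gamma$.

If $f=\gamma+g$, then (F3), (7) and $\|g\otimes g\|_W^2\le2\|g\|_2^2\|g\|_V^2$ give
$$\operatorname{dist}_V(g,\mathcal N_\gamma)\le C\big(\sqrt D+\|g\|_2\|g\|_V\big). \tag{8}$$

Finally, $v,v',w,w'$ are the vertices of a rectangle. With $\xi=v'-v$ and $\zeta=w'-v$, Carleman's representation reads
$$d\mu=c\,\delta_0(\xi\cdot\zeta)\,d\xi\,d\zeta\,dv,$$
where $\delta_0$ is the Dirac mass. The same formula holds with any vertex as base point.

Let $\Gamma=\{\frac12\le|\xi|/|\zeta|\le2\}$. For fixed $v,w$ this is the set $|\sigma\cdot z|\le\frac35|z|$, of $\sigma$-measure $\frac35$. Integrating $\zeta$ over an annulus in $\xi^\perp$ gives
$$\int_\Gamma FF'_*\,d\mu=\int_\Gamma FF'\,d\mu=C\iint|\xi|F(v)F(v+\xi)\,d\xi\,dv=CN. \tag{9}$$

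## 3. Entropy flux and entropy production

In this section $F=F(v)\geq0$ is nonzero and $\langle v\rangle^qF$ is bounded. Put
$$\tau=1/\rho,\qquad s=-h/\rho,\qquad p(\tau,s)=(2\pi e)^{-1}\tau^{-5/3}e^{2s/3}.$$
For a Maxwellian, $J=0$ and $P=p(\tau,s)$.

**Proposition 5.** There are universal constants $C,\delta_*>0$ such that:

(a) $|J|\le C(\sqrt{ND}+D)$;

(b) if $\delta:=\sqrt{D/N}\le\delta_*$, then $P\ge p(\tau,s-C\delta)$.

Both statements are invariant under the rescalings $F\mapsto\lambda F(v_0+rv)$. The proof needs two lemmas.

**Lemma 6.** Let $S\subset\mathbb R^6$ be symmetric under $v\leftrightarrow w$, and put $N_S=\iint_S|z|FF_*$. Then
$$\iint_S|z|FF_*\,|\log(F/F_*)|\le C\big(\sqrt{NN_S}+D\big).$$

*Proof.* We may assume $D<\infty$. By symmetry it suffices to treat $\log_+(F/F_*)$. We have
$$\log_+\frac F{F_*}\le\log_+\frac{FF_*}{F'F'_*}+\log_+\frac{F'}{F_*}+\log_+\frac{F'_*}{F_*}.$$
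Integrate against $FF_*\,d\mu$ over $S\cap\Gamma$. The left side gives $\frac35$ of the integral to be estimated.

Since $a\log_+(a/b)\le a+2(a-b)\log(a/b)$, the first term on the right contributes at most $N_S+8D$. Since $F_*\log_+^2(F'/F_*)\le F'$, Cauchy–Schwarz and (9) bound the second by $C\sqrt{NN_S}$. The third is treated in the same way. Finally $N_S\le\sqrt{NN_S}$. ∎

The next lemma combines compactness and linearization, in the manner of [BE].

**Lemma 7.** Suppose $D(F_n)/N(F_n)\to0$. After rescaling and passing to a subsequence, $N(F_n)$ is bounded above and below, and there are Maxwellians $\gamma_n^2$, whose parameters converge to those of a Maxwellian, such that
$$\|f_n-\gamma_n\|_V\le C\sqrt{D(F_n)}.$$

*Proof. Step 1: normalization.* Let $\kappa=1/20$. Rescale so that
$$\int F_n=1,\qquad\int_{|v|\le1}F_n=\sup_{v_0}\int_{|v-v_0|\le1}F_n=1-\kappa .$$
Then $\iint_{|z|\ge1}F_nF_{n*}\ge\kappa$, so $N\ge\kappa$. With $I_n=\int_{|w|\ge6}|w|F_n$ we also have $N\le2(6+I_n)$.

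If $|v|\le1$ and $|w|\ge6$, then on $\Gamma$ we have $|\xi|,|\zeta|\ge|z|/\sqrt5>2$. Hence $|v'|,|w'|>1$. Integrating $FF_*\le2(ff_*-f'f'_*)^2+2F'F'_*$ over this set gives
$$\tfrac12(1-\kappa)I_n\le2D+4\kappa(6+I_n)\le(4\kappa+o(1))(6+I_n).$$
So $I_n$ and $N$ are bounded, and $D\to0$. Along a subsequence, $f_n\rightharpoonup\gamma$ in $V$ for some $\gamma\ge0$.

*Step 2: $\gamma\ne0$.* Choose $L$ so that $S=\{|z|\ge1,\ |v|,|w|\le L\}$ satisfies $\iint_SF_nF_{n*}\ge\kappa/2$ for all $n$. By (7),
$$\int_Sf_nf_{n*}f_n'f_{n*}'\,d\mu\ge\kappa/2-\sqrt{ND}. \tag{10}$$
Use $f'f'_*\le\frac12(F'+F'_*)$, the symmetry $\sigma\to-\sigma$, and Carleman's representation based at $v'$, in polar coordinates. The left side of (10) is then at most
$$C\sup_{|v'|\le2L}\iint_{S^2\times S^2}G_{n,v'}(\omega)G_{n,v'}(\omega')\,\delta_0(\omega\cdot\omega')\,d\omega\,d\omega',$$
where
$$G_{n,v'}(\omega)=\int_0^{2L}f_n(v'+r\omega)\,r\,dr,\qquad\|G_{n,v'}\|_{L^2(S^2)}^2\le2L\|f_n\|_2^2 .$$

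Suppose $\gamma=0$. Then $G_{n,v_n'}\rightharpoonup0$ for every bounded sequence $v'_n$. The operator with kernel $\delta_0(\omega\cdot\omega')$ is the Funk transform. It is compact on $L^2(S^2)$, because its eigenvalues on spherical harmonics are the Legendre values $2\pi P_j(0)$, which tend to zero. So the supremum tends to zero, contradicting (10).

*Step 3: strong convergence.* We have $f_n\otimes f_n\rightharpoonup\gamma\otimes\gamma$ in $W$. By (7) and (F1), $\gamma^2$ is a Maxwellian. Put $g_n=f_n-\gamma$. By (7) and (F2),
$$\langle f_n\otimes f_n,g_n\otimes\gamma\rangle_W=\langle f_n\otimes f_n,\mathcal P(g_n\otimes\gamma)\rangle_W+o(1)\to0 .$$
The left side equals $\int f_ng_n\Psi_n\,dv$, where $\Psi_n(v)=\int|v-w|f_n(w)\gamma(w)\,dw$.

The functions $|v-\cdot|\gamma/\langle v\rangle$, $v\in\mathbb R^3$, form a relatively compact subset of $L^2$. Hence $(\Psi_n-\Psi)/\langle v\rangle\to0$ uniformly, where $\Psi=\int|v-w|\gamma(w)^2dw$ is comparable to $\langle v\rangle$. Since also $\int\gamma g_n\Psi\to0$, we get $\int g_n^2\Psi\to0$. Thus $f_n\to\gamma$ in $V$.

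*Step 4: linearization.* Let $\gamma_n$ minimize $\|f_n-\gamma_n\|_V$ among square roots of Maxwellians with parameters in a compact neighbourhood of those of $\gamma$. The minimizing parameters converge to those of $\gamma$, so they are eventually interior. Then $f_n-\gamma_n$ is $V$-orthogonal to the tangent space $\mathcal N_{\gamma_n}$. Apply (8) and absorb the quadratic term. ∎

*Proof of Proposition 5.* Lemma 6 gives $|J|\le C(N+D)$, which proves (a) when $\delta$ is bounded below. If $\delta=0$, use (F1).

If the proposition fails, there is therefore a sequence $F_n$ with $0<\delta_n\to0$ that violates (a) or (b) with constant $n$. Apply Lemma 7 and drop the index. Then $f=\gamma+g$ with $M=\gamma^2$ and $\|g\|_V\le C\delta$, and $N$ is comparable to $1$.

Let $B=\{|g|>\gamma/2\}$. On $B$ we have $F\le9g^2$ and $M\le2\gamma|g|$. Hence
$$\int_B\langle v\rangle F\le C\delta^2,\qquad\int_B\langle v\rangle^3M\le C\delta .$$
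Off $B$ we have $|F-M|+|F\log F-M\log M|\le C\langle v\rangle^2\gamma|g|$. So the moments $\rho,\rho u,h,\Phi$ of $F1_{B^c}$ differ from those of $M$ by $O(\delta)$. In particular $J(F1_{B^c})=O(\delta)$.

The set $S=\{v\in B\text{ or }w\in B\}$ has $N_S\le C\delta^2$. By Lemma 6, its contribution to $J$ is also $O(\delta)$. So (a) holds along the sequence with a fixed constant.

For (b), note that $\rho=\rho_M+O(\delta)$ and that $u$ is bounded. From $F\ge M+2\gamma g$,
$$P=\int(v_1-u)^2F\ge P_M-C\delta.$$
On $B$ use $F\log F\ge-\lambda F-e^{-\lambda}$ with $\lambda=|v|+\log(1/\delta)$. Together with the estimate off $B$, this gives $h\ge h_M-C\delta$. Since $P_M=p(\tau_M,s_M)$, (b) also holds with a fixed constant. This is a contradiction. ∎

## 4. Proof of Theorem 4

We use an interaction functional of the type introduced by Bony [B] and Cercignani [Ce]. Zhu [Z] uses the kernel $\operatorname{sgn}(v_1-w_1)$ and recovers $|v-w|$ from the dissipation. We restrict the sign kernel to a narrow velocity window, which produces the small factor we need.

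By (3) and (4), the mass and energy are bounded. Taking $\varphi=|\log r|\,1_{\{|v_1-c|\le r\}}$ and $M=M_\circ$ in (4) gives
$$\sup_{t,c}\iint_{|v_1-c|\le r}F\,dx\,dv\le C\omega,\qquad\omega:=1/|\log r| . \tag{11}$$

Let $k$ be the odd $\ell$-periodic function equal to $\frac12-x/\ell$ on $(0,\ell)$, so that $k'=\delta_0-1/\ell$. Put
$$\phi(z_1)=z_1/r+\operatorname{sgn}(z_1)1_{\{|z_1|\le r\}},$$
$$\mathcal B(t)=\int k(x-x')\phi(v_1-w_1)F(t,x,v)F(t,x',w)\,dx\,dx'\,dv\,dw .$$
Then $z_1\phi(z_1)\ge|z_1|$ and $|\mathcal B|\le C/r$. Equation (1) gives
$$\mathcal B'=\int z_1\phi\,F(x,v)F(x,w)-\frac1\ell\int z_1\phi\,F(x,v)F(x',w)+\frac2\varepsilon\int k\,\phi\,Q(x,v)F(x',w).$$
This is justified by mollifying $k$, since $\langle v\rangle^qF$ is bounded.

The second term is $O(1/r)$. In the third, the part $z_1/r$ of $\phi$ contributes nothing, because collisions conserve mass and momentum. By (11) and (7), the rest is at most $C\omega\varepsilon^{-1}\int\sqrt{ND}\,dx$ in absolute value.

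Let $\mathbf N$, $\mathbf N_1$, $\mathbf D$ be the integrals over $[0,t]\times\Omega$ of $N$, $\iint|z_1|FF_*$ and $D$. They are finite, and we have shown
$$\mathbf N_1\le C/r+C\omega\varepsilon^{-1}\sqrt{\mathbf N\mathbf D}.$$

Integrate $FF_*\le2F'F'_*+2(ff_*-f'f'_*)^2$ against $|\sigma_1|\,d\mu$. Since $\int|\sigma_1|\,d\sigma=\frac12$ and $|z||\sigma_1|=|v_1'-w_1'|$, we obtain $\mathbf N\le4\mathbf N_1+4\mathbf D$. Therefore
$$\mathbf N\le C/r+C(1+\omega^2\varepsilon^{-2})\mathbf D .$$
Now use Proposition 5(a) and $\mathbf D=\varepsilon\Sigma$:
$$\int_0^t\!\!\int|J|\le C\sqrt{\varepsilon\Sigma/r}+C(\varepsilon+\omega)\Sigma\le C(\varepsilon+\omega)\Sigma+\frac{C\varepsilon}{r\omega}.$$
For the last assertion take $r=\sqrt\varepsilon$ and use $\Sigma\le K$. ∎

Cauchy–Schwarz gives $\int_0^t\!\int\sqrt{(1+\rho)D}\le C\sqrt{\varepsilon\Sigma}$. Hence, for every $\kappa>0$ and all sufficiently small $\varepsilon$,
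$$\operatorname{Err}(t):=\int_0^t\!\!\int_\Omega\Big(|J|+\sqrt{(1+\rho)D}\Big)\le\kappa\,\Sigma(t)+C_\kappa\varepsilon\qquad(t\le T). \tag{12}$$

## 5. Weighted relative entropy in the mass coordinate

Let $F$ have total mass $\mathfrak m>0$. Define the Lipschitz function $m(t,x)$ on $[0,T]\times\mathbb R$ by
$$m_x=\rho,\qquad m_t=-\rho u,\qquad m(0,0)=0.$$
Then $m(t,x+\ell)=m(t,x)+\mathfrak m$.

A *reference flow* is a Lipschitz solution $(\bar\tau,\bar u,\bar\theta)(t,m)$ of the Lagrangian Euler equations
$$\bar\tau_t=\bar u_m,\qquad\bar u_t=-\bar p_m,\qquad\bar s_t=0,\qquad\bar p=\bar\theta/\bar\tau=p(\bar\tau,\bar s),$$
with $\bar\tau,\bar\theta$ positive and $\mathfrak m$-periodic, and $\bar u(t,m+\mathfrak m)=\bar u(t,m)+\Delta$ for a constant $\Delta$. Its expansion rate is $a=\partial_t\log\bar\tau$, which is the Eulerian velocity gradient. We have
$$\bar u_m=a\bar\tau,\qquad\bar\theta_t=-\tfrac23a\bar\theta,\qquad\bar p_t=-\tfrac53a\bar p. \tag{13}$$

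Barred functions and their partial derivatives are always evaluated at $(t,m(t,x))$. Fix a smooth function $b$ with $b(x+\ell)=b(x)+\Delta$. Then $\tilde u=\bar u-b(x)$ is periodic in $x$. Only Section 7 uses $b\neq0$. Define
$$\bar M=M_{(1/\bar\tau,\tilde u,\bar\theta)},\qquad\mathcal K=\tfrac12\int|v-\tilde ue_1|^2F\,dv,$$
$$\eta=\bar\theta H(F|\bar M)=\mathcal K+\bar\theta h+\rho\bar\theta(\bar s-\tfrac52)+\bar p. \tag{14}$$
Replacing $\tilde u$ by $u$ lowers $\eta$ by $\frac12\rho(u-\tilde u)^2$. Hence $\eta\ge\frac12\rho(u-\tilde u)^2$.

**Lemma 8.** In time-integrated form,
$$\frac d{dt}\int\eta+\frac1\varepsilon\int\bar\theta D\le\int\Big(-aR+\bar\theta_mJ+b'(\rho u^2+P-\rho u\tilde u-\bar p)\Big), \tag{15}$$
where
$$R=\rho\bar\tau(P-\bar p)+\tfrac53\bar p(1-\rho\bar\tau)+\tfrac23\bar\theta(h+\rho\bar s).$$

*Proof.* For Lipschitz $\psi$, the composite $\psi(t,m(t,x))$ has $t$-derivative $\psi_t-\rho u\psi_m$ and $x$-derivative $\rho\psi_m$. On $\{\rho>0\}$ this holds a.e. because $m(t,\cdot)$ pushes $\rho\,dx$ to Lebesgue measure.

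At a.e. point of $\{\rho=0\}$ the differential of $m$ vanishes, so the two derivatives are $\psi_t$ and $0$. There we only use $\bar p_t=-\frac53a\bar p$ and bounds on $a$. By continuity of the reference flow, these hold on every line $m=\text{const}$ wherever the time derivative exists.

The conservation laws and (3) now give
$$\begin{aligned}
\frac d{dt}\int\bar\theta h&\le\int\big(h\bar\theta_t+\bar\theta_mJ-\bar\theta D/\varepsilon\big),\\
\frac d{dt}\int\big(\rho\bar\theta(\bar s-\tfrac52)+\bar p\big)&=\int\big(\rho\bar\theta_t(\bar s-\tfrac52)+\bar p_t+\rho u\bar u_t\big),\\
\frac d{dt}\int\mathcal K&=\int\big(-\rho u\bar u_t-\rho P\bar u_m+\rho\tilde u\bar u_t+b'(\rho u^2+P-\rho u\tilde u)\big).
\end{aligned}$$
In the last line the energy has constant coefficient, so no energy flux appears. Moreover,
$$\int\rho\tilde u\bar u_t=-\int\tilde u\,\partial_x\bar p=\int\bar p(\rho\bar u_m-b').$$
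Add the three lines and use (13). ∎

In the next lemma, constants depend only on a compact set containing the reference states.

**Lemma 9.**

(a) $R\ge-C\sqrt{\rho D}$.

(b) Let $b=0$, $\chi=(v_1-\bar u)^2-\frac13|v-\bar ue_1|^2$ and $A=\int\chi F\,dv$. Then $|A|\le C(\eta+\sqrt D)$.

*Proof.* (a) If $\rho=0$, then $R=\frac53\bar p>0$. Otherwise $R=\rho\bar\tau(P-\mathcal T)$, where
$$\mathcal T=\bar p\,\big[1-\tfrac53(\tau/\bar\tau-1)+\tfrac23(s-\bar s)\big]$$
is the tangent plane at $(\bar\tau,\bar s)$ to the convex function $p(\tau,s)$. Since $P\geq0$, we may assume $\mathcal T>0$.

Put $n=N/\rho$. There is $w_0$ with $\int|v-w_0|F\le n$. Among densities with given mass and given first absolute moment about $w_0$, an exponential density maximizes the entropy. Hence
$$s\le\log\tau+3\log(n\tau)+C.$$
Maximizing over $\tau$ gives $\mathcal T\le\bar p(C+2\log n)$. Thus $n\ge c>0$ and $\mathcal T\le C\sqrt n$.

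Note that $\delta\sqrt n=\sqrt{D/\rho}$. If $\delta>\delta_*$, then $\mathcal T\le C\sqrt{D/\rho}$. If $\delta\le\delta_*$, Proposition 5(b) and convexity give
$$P\ge\mathcal T-C\delta\ge\mathcal T-C\sqrt{D/\rho}.$$
Both cases yield (a).

(b) Let $H=H(F|\bar M)$. Since $\int\chi\bar M=0$, (5) proves the claim when $H$ is bounded below.

For small $H$, write $f=\gamma+g$ with $\gamma^2=\bar M$. Split $g=g_0+g_1$, where $g_0$ is the $L^2$ projection onto $\mathcal N_\gamma$. Then
$$\|g\|_2^2\le H,\qquad\|g\|_V\le C\|g\|_2+\|g_1\|_V,\qquad\|g_1\|_V\le C\operatorname{dist}_V(g,\mathcal N_\gamma).$$
So (8) gives $\|g_1\|_V\le C(\sqrt D+H)$. As $\chi\gamma\perp\mathcal N_\gamma$,
$$A=2\int\chi\gamma g_1+\int\chi g^2 .$$
The first term is at most $C\|g_1\|_2$ in absolute value.

On the set $\{\log(F/\bar M)\ge2+|v-\bar ue_1|^2/4\bar\theta\}$, the integrand of $H$ dominates $c\langle v\rangle^2F$. This set contributes at most $CH$ to $\int|\chi|g^2$. On its complement $|g|\le Ce^{-c|v|^2}$, so the contribution is at most
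$$\|g\|_2\|\chi g_0\|_2+C\|g_1\|_2\le C(H+\sqrt D).\qquad∎$$

## 6. Proofs of Theorems 1 and 2

We may assume that $F$ and $U$ have the same mass $\mathfrak m$. Indeed, if $F$ has mass $\lambda\mathfrak m$, then $F/\lambda$ solves (1) with $\varepsilon/\lambda$, and
$$\mathcal H(F|M_U)=\lambda\mathcal H(F/\lambda\,|M_U)+\mathfrak m(\lambda\log\lambda-\lambda+1).$$
In particular $\lambda$ is close to $1$ when the initial relative entropy is small.

Let $U=(\rho^E,u^E,\theta^E)$ be a Lipschitz solution with $\partial_xu^E\ge-\Lambda$, where $\Lambda\ge1$. Its Lagrangian form is a reference flow with $\Delta=0$, and we take $b=0$. Its particle paths $X(t,m)$ satisfy $X_t=\bar u$, $X_m=\bar\tau$ and $X(0,0)=0$. Put
$$Z=X(t,m(t,x)),\qquad y=x-Z.$$
Then $\bar M=M_{U(t,Z)}$, the function $y$ is periodic, and $y_x=1-\rho\bar\tau$.

The term $-aR$ in (15) has the wrong sign where the flow compresses. To correct it, define
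$$\mathcal E=\int\Big(\eta+\Lambda\rho y(u-\bar u)+\Lambda^2\rho y^2\Big)dx .$$
Since $\Lambda|y(u-\bar u)|\le\frac13(u-\bar u)^2+\frac34\Lambda^2y^2$, the functional $\mathcal E$ is comparable to $\int(\eta+\rho y^2)$. By (5),
$$\|y_x\|_{L^1}+\|y\|_{L^\infty}\le C(\sqrt{\mathcal E}+\mathcal E). \tag{16}$$

Conservation of mass and momentum gives
$$\frac d{dt}\int\rho y^2=2\int\rho y(u-\bar u),$$
$$\frac d{dt}\int\rho y(u-\bar u)=\int\big(\rho(u-\bar u)^2+y_x(P-\bar p)\big)=\int\big(\tfrac23\eta+A-R\big).$$
The last equality follows from (14) and $A=P+\rho(u-\bar u)^2-\frac23\mathcal K$. Together with (15),
$$\mathcal E'+\frac1\varepsilon\int\bar\theta D\le\int\Big(-(a+\Lambda)R+\Lambda(\tfrac23\eta+A)+2\Lambda^2\rho y(u-\bar u)+\bar\theta_mJ\Big).$$
Now $a+\Lambda\ge0$, so Lemma 9 yields
$$\mathcal E(t)+(\min\bar\theta)\,\Sigma(t)\le\mathcal E(0)+C_0\int_0^t\mathcal E+C_1\operatorname{Err}(t).$$
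Use (12) with $\kappa=\min\bar\theta/(2C_1)$, and then Gronwall's lemma. After enlarging the constants, for $\varepsilon\le\varepsilon_0$,
$$\sup_{t\le T}\mathcal E(t)+\Sigma(T)\le C_0\,\mathcal E(0)+C_1\varepsilon. \tag{17}$$
Here $C_0$ depends only on $T$, $\Lambda$ and the compact set of states. The constants $C_1$ and $\varepsilon_0$ may also depend on $K$, $\ell$ and the Lipschitz norm of $U$.

**Proof of Theorem 1.** Let $\mathcal H_0=\mathcal H(F_0|M_{U(0)})$. If $\mathcal H_0+\varepsilon$ is bounded below, the claim follows from (3) and (6). So assume it is small. Then $K$ is bounded, by (6).

At $t=0$ we have
$$\|y\|_\infty\le C\|\rho-\rho^E\|_{L^1}\le C\sqrt{\mathcal H_0}.$$
Since $U$ is Lipschitz, (6) gives $\mathcal E(0)\le C\mathcal H_0$. At time $t$, (6) gives
$$\mathcal H(F(t)|M_{U(t)})\le C\big(\mathcal E(t)+\|y(t)\|_\infty^2\big).$$
Now (16) and (17) finish the proof. ∎

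For discontinuous flows we use the following substitute for Lipschitz continuity.

**Lemma 10.** Let $Z_n$ be nondecreasing Lipschitz functions on intervals $I_n$ of length at most $\ell$. Assume $\sup_{I_n}|Z_n-x|\to0$ and $|\{Z_n'<c\}|\to0$ for some $c>0$. Let $g_n$ be uniformly bounded functions with values in a Banach space, with $g_n\to g$ in $L^1(\Omega)$. Then $\int_{I_n}\|g_n\circ Z_n-g\|\,dx\to0$.

*Proof.* For bounded periodic $\varphi$ and large $n$, a change of variables gives
$$\int_{I_n}\|\varphi\circ Z_n\|\le\frac2c\|\varphi\|_{L^1}+\sup\|\varphi\|\;|\{Z_n'<c\}|.$$
Apply this to $\varphi=g_n-\tilde g$, with $\tilde g$ continuous and close to $g$ in $L^1$. Then use that $\tilde g\circ Z_n-\tilde g\to0$ uniformly. ∎

**Proof of Theorem 2.** Multiplying the density by a constant preserves (2), so we may assume that every $U^k$ has mass $\mathfrak m$. Let $\mathcal E_k$ be the functional built from $U^k$.

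Fix $k$ and let $\varepsilon\to0$. Then $Z(0,\cdot)$ converges uniformly to the map $Z^k$ defined by
$$\int_0^{Z^k(x)}\rho^k(0,x')\,dx'=\int_0^x\rho^E(0,x')\,dx'.$$
The maps $Z^k$ are uniformly bi-Lipschitz and tend uniformly to the identity. By (6) and Lemma 10,
$$\lim_{k\to\infty}\limsup_{\varepsilon\to0}\mathcal E_k(0)=0.$$
Since $C_0$ in (17) does not depend on $k$, the same holds for $\sup_t\mathcal E_k(t)$.

Take any $\varepsilon_n\to0$ and $t_n\to t$. Choose $k_n\to\infty$ so slowly that $\mathcal E_{k_n}(t_n)\to0$. By (16), Lemma 10 applies to the corresponding maps $Z_n$ and to $g_n=U^{k_n}(t_n)$. Hence, by (6),
$$\mathcal H(F^{\varepsilon_n}(t_n)|M_{U(t_n)})\le C\mathcal E_{k_n}(t_n)+C\int|U^{k_n}(t_n,Z_n)-U(t_n,x)|^2dx\to0.\qquad∎$$

## 7. Expansion into vacuum

### The Euler flow

We describe $U^{\rm vac}$ in the mass coordinate $m\in(0,1)$. It is isentropic, with density $c^3$ and temperature $\frac35c^2$, where $c$ is the sound speed. In this subsection $u$ denotes its velocity. In terms of $\alpha=c+u/3$ and $\beta=c-u/3$, the equations are
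$$\alpha_t+c^4\alpha_m=0,\qquad\beta_t-c^4\beta_m=0.$$

The left fan is
$$c=(m/t)^{1/4},\qquad u=-3(1-c),\qquad0<m\le\min\big(t,\tfrac1{4t}\big).$$
The right fan is its image under $(m,u)\mapsto(1-m,-u)$. For $t\le\frac12$ the gas between them is at rest, with $c=1$.

For $t\ge\frac12$ the fans interact in the region $\frac1{4t}\le m\le1-\frac1{4t}$. There the flow is the classical hodograph solution
$$t=\frac{2(1+\alpha\beta)}{(\alpha+\beta)^3},\qquad m=\frac12+\frac{(\alpha-\beta)(\alpha\beta+3)}8,\qquad\alpha,\beta\le1,\quad\alpha+\beta>0 .$$
To verify this, differentiate:
$$t_\alpha=\frac{2(\beta^2-2\alpha\beta-3)}{(\alpha+\beta)^4}<0,\qquad m_\alpha=-c^4t_\alpha,\qquad m_\beta=c^4t_\beta ,$$
and symmetrically $t_\beta<0$. The sides $\beta=1$ and $\alpha=1$ match the two fans. Each level curve of $t$ joins these sides, and along it $m$ and $u$ increase strictly with $\alpha$. So the map is a diffeomorphism onto the interaction region, and its inverse solves the equations. Also $c^2\ge1/(2t)$ there, because $1+\alpha\beta\ge\alpha+\beta$.

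Thus the flow is locally Lipschitz on $(0,\infty)\times(0,1)$, and $u_m\ge0$. In Eulerian variables, $t\mapsto M_{U^{\rm vac}(t)}$ is continuous in $L^1$.

### Proof of Theorem 3

As in Section 6, we may assume that $F^\varepsilon$ has mass one. The hypothesis gives a uniform bound $K$. Choose $d>0$ with $\ell>1+6T+4d$, and let $\nu\in(0,d/3)$ be small. Below, $C$ is independent of $\nu$ and $\varepsilon$.

*Step 1: the cut-off.* Following [HLW, LWW], we stop each fan at a state of positive density on its wave curve. Take the flow at time $t+\nu$ and replace it by the constant states
$$(c,u)=(\nu,-3(1-\nu))\ \text{ for }m\le\nu^4(t+\nu),\qquad(c,u)=(\nu,3(1-\nu))\ \text{ for }1-m\le\nu^4(t+\nu).$$
This is an exact Lipschitz solution on $[0,T]\times[0,1]$. It extends to a reference flow with $\Delta=6(1-\nu)$ and $a\ge0$.

Let $b=\Delta b_0$, where $b_0$ is a fixed smooth nondecreasing function that vanishes on $[-3T-2d,\,1+3T+2d]$ and satisfies $b_0(x+\ell)=b_0(x)+1$.

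For $0\le m\le1$ put $X(t,m)=\frac12+\int_{1/2}^m\bar\tau\,dm'$. Then $X_t=\bar u$. The cut-off only lowers $\bar\tau$, so $X\in[-3T-d,\,1+3T+d]$. With $y=x-X(t,m(t,x))$, define
$$E=\int_\Omega\eta\,dx,\qquad Y=\int_{\{0<m<1\}}\rho y^2\,dx .$$

*Step 2: a Gronwall inequality uniform in $\nu$.* The interval $\{0<m(t,\cdot)<1\}$ has length at most $\ell$ and carries the mass of one period. Its centre of mass moves with the total momentum. So it stays in a bounded set, and $|\tilde u|\le C$.

Since $b$ vanishes within distance $d$ of $X$, on this interval we have $|b|\le C|y|$ and $0\le b'\le Cy^2$. No mass crosses its ends. Therefore
$$\int_\Omega\rho b'\le CY,\qquad Y'=2\int_{\{0<m<1\}}\rho y(u-\tilde u-b)\le C(E+Y).$$

Inequality (4) with $\varphi=|v-\tilde ue_1|^2/4\bar\theta$ gives $\mathcal K\le C(\eta+\bar p)$. The first bound in (5) gives $\bar p\le2\eta+2\bar\theta\rho$. Both constants are universal, and $\bar\theta\le\frac35$. Hence
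$$\int|v|^2F\,dv\le C(\eta+\rho).$$
So the term containing $b'$ in (15) is at most $C(E+Y)$. Using $a\ge0$ and Lemma 9(a), we obtain
$$(E+Y)(t)+\tfrac35\nu^2\Sigma(t)\le(E+Y)(0)+C\int_0^t(E+Y)+C_\nu\operatorname{Err}(t).$$

For fixed $\nu$, as $\varepsilon\to0$, the quantity $(E+Y)(0)$ converges to its value for the datum $M_0$. For that datum $\eta=0$ on $[\nu,1-\nu]$, and $\eta\le C$ on the rest of $[0,1]$ by (14). In the vacuum $\eta=\frac35\nu^5$. Also $|y|\le C\nu$ on $[0,1]$. So (12) and Gronwall's lemma give
$$\limsup_{\varepsilon\to0}\ \sup_{t\le T}\,(E+Y)(t)\le C\nu. \tag{18}$$

*Step 3: removing the cut-off.* Take any $\varepsilon_n\to0$ and $t_n\to t$. By (18) we can choose $\nu_n\to0$ so slowly that $(E+Y)(t_n)\to0$. Fix $\kappa\in(0,\frac12)$ and let
$$I_n=\{x:\ \kappa\le m(t_n,x)\le1-\kappa\}.$$

For large $n$, the reference flow on $I_n$ is the uncut flow at time $t_n+\nu_n$. Its states lie in a compact set depending only on $\kappa$ and $T$. By (5),
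$$\|F^{\varepsilon_n}(t_n)-\bar M\|_{L^1(I_n\times\mathbb R^3)}\to0,\qquad\|y_x\|_{L^1(I_n)}\to0 .$$
Together with $Y\to0$, this gives $\sup_{I_n}|y|\to0$. Hence, for large $n$, $b=0$ on $I_n$ and $\bar M=M_{U^{\rm vac}(t_n+\nu_n,\,x-y)}$ there. Lemma 10, with values in $L^1(\mathbb R^3)$, yields
$$\|F^{\varepsilon_n}(t_n)-M_{U^{\rm vac}(t_n)}\|_{L^1(I_n\times\mathbb R^3)}\to0 .$$

Both densities have mass one, and $F^{\varepsilon_n}(t_n)$ has mass $2\kappa$ outside $I_n$. So the upper limit of their $L^1(\Omega\times\mathbb R^3)$ distance is at most $4\kappa$. Let $\kappa\to0$. ∎
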